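\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}

\begin{document}

\title{Bilinear sums and rough numbers in almost all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Type II estimate with a power saving in almost all intervals of length $X^\eps$, for every $\eps>0$. The coefficients are arbitrary, and the shorter variable may be as large as $X^{1/6}$, however small $\eps$ is. This gives cases of Montgomery's mean value conjecture at exponents that are not even integers. It also shows, with no input on zeta zeros beyond the Vinogradov--Korobov region, that almost all intervals $(x,x+x^\eps]$ contain the expected number of $x^{1/6}$-rough numbers and at least $x^\eps/(50\log x)$ primes. The proof uses the expansion of a graph of fractions.
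\end{abstract}

\maketitle

\section{Introduction and background}

Let $\mathcal R(z)$ be the set of \emph{$z$-rough numbers}, the natural numbers with no prime factor below $z$. Gafni and Tao \cite{gt} confirmed a prediction of Erd\H{o}s about rough numbers between consecutive primes. Their main tool is that almost all very short intervals near $X$ contain the expected number of elements of $\mathcal R(z)$, for suitable $z=X^{o(1)}$. When $z$ is a fixed power of $X$, and above all when one wants primes, the parity problem intervenes and estimates for bilinear sums are needed.

Let $K\ge2$ be fixed. Let $\alpha,\beta$ be sequences bounded by $1$ and supported on $(P,2P]$ and $[X/KP,KX/P]$ respectively, and put
$$A(t)=\sum_a\frac{\alpha(a)}{a^{1+it}},\qquad B(t)=\sum_m\frac{\beta(m)}{m^{1+it}}.$$
The behavior of $\alpha*\beta$ in almost all intervals of length $H$ is governed by $\int_{|t|\le X/H}|AB|^2\,dt$, which is trivially at most $X^{o(1)}$. If $P\le H$, then the integral of $|B|^2$ is bounded, so any pointwise saving in $A$ passes to the product. This observation is basic to Harman's sieve \cite{harman} and to the Matom\"aki--Radziwi\l\l{} theorem \cite{mr}. If $P>H$ it loses a factor $P/H$. Large value theorems, up to and including that of Guth and Maynard \cite{gm}, recover the loss only when $H$ is not too small or $P$ is in a special position. Our main result gives a range of $P$ that does not shrink with $H$.

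\begin{theorem}[Type II estimate]\label{main}
For all $0<\eps<1$ and $\delta>0$ there is $c>0$ such that, whenever $X^\eps\le P\le KX^{1/6}$,
\begin{equation}\label{typeii}
\int_{\substack{|t|\le X^{1-\eps}\\ |A(t)|\le X^{-\delta}}}|A(t)B(t)|^2\,dt\ll X^{-c}.
\end{equation}
\end{theorem}

The excluded $t$ have measure $X^{O_\eps(\delta)}$. Thus a thin set of characters $n^{it}$ is the only obstruction to the equidistribution of $\alpha*\beta$ in almost all intervals of length $X^\eps$.

Montgomery's mean value conjecture \cite[Chapter 7]{ten} asserts that
$$\int_0^T\Big|\sum_{N<n\le2N}a_nn^{it}\Big|^s\,dt\le (NT)^{o(1)}(N^s+TN^{s/2})$$
for $|a_n|\le1$ and real $s\ge2$. It is classical for even integers $s$. We obtain it on a neighborhood of each even integer $2k\ge12$, as soon as the first term dominates there by a power.

\begin{corollary}\label{mont}
Let $k\ge6$ be an integer and $0<\eps<1$. There is $c>0$ such that the integral above is $O(N^s\log N)$ whenever $|a_n|\le1$, $T\le N^{k-\eps}$ and $s\ge2k-c$.
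\end{corollary}

Our other application returns to rough numbers. Let $\omega$ be the Buchstab function.

\begin{theorem}\label{primes}
Fix $0<\eps<1$, $u\ge6$ and $C>0$. For all $x\in[X,2X]$ outside a set of measure $O(X/\log^CX)$, the interval $(x,x+x^\eps]$ contains $(u\,\omega(u)+o(1))x^\eps/\log x$ elements of $\mathcal R(X^{1/u})$ and at least $x^\eps/(50\log x)$ primes.
\end{theorem}

\begin{remark}
Earlier sieve arguments found primes in almost all intervals of length $x^\theta$ for $\theta>1/20$ (Jia \cite{jia}) and $\theta>1/21.5$ (Li \cite{li}, where the history is given). On the Riemann hypothesis, Selberg \cite{selberg} reached any length growing faster than $\log^2x$. A proof of the Riemann hypothesis has very recently been announced (see \cite{pintz}). Granting it, the statement about primes in Theorem \ref{primes} is not new, and what we offer there is an independent proof. Theorem \ref{main} and Corollary \ref{mont} concern arbitrary coefficients, and to our knowledge they were not known even on the Riemann hypothesis.
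\end{remark}

\begin{remark}
We obtain no useful value of $c$. We also do not settle the question in \cite{gt} of whether infinitely many prime gaps contain no rough number. That question concerns individual shifts, whereas we need to average over $X^\eps$ of them.
\end{remark}

Here is the idea of the proof of Theorem \ref{main}. Join each integer $m$ to the fractions $m/a$ with $P<a\le2P$, and identify fractions that are very close together. A failure of \eqref{typeii} gives a large singular value of a weighted version of this graph, with a singular vector $G(y)$. The sequence $\beta$ may be supported on numbers with no small prime factor. Nevertheless, a translation symmetry shows that the anomaly is still present on the multiples of a typical small prime $j$. The dilates $G(jy)$ then supply polynomially many large singular values, and the graph has many small sets that fail to expand.

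Now let $a$ run over primes. If $a_1\cdots a_k$ divides $pm+r$, where $p\asymp P$ is prime and $r$ is small, then the edges from $m$ to the fractions $m/a_i$ lie in Cayley graphs of $(\Z/p\Z)^\times$, which do expand. The main difficulty is that such configurations are very rare, so the non-expanding sets might avoid them. We use translations and dilations once more to spread these sets until they cannot.

Playing multiplicity against expansion is the strategy of Sarnak and Xue \cite{sx} and of Bourgain and Gamburd \cite{bg}. Splitting a divisibility graph into local pieces by recording an auxiliary label was suggested by the work of Helfgott and Radziwi\l\l{} \cite{hr} and by the dilation graphs of \cite{oai}. We measure non-expansion by common information in the sense of G\'acs and K\"orner \cite{gk}, using the language of Kolmogorov complexity and the Ahlswede--K\"orner covering argument as in \cite{mmrv,suv}. The sieve in Section \ref{sieve} adapts those of Duke, Friedlander and Iwaniec \cite{dfi} and Ford and Maynard \cite{fm}.

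\subsection{Notation}
The parameter $X$ tends to infinity, possibly along a sequence. We write $Y\lap Z$ or $Z\gap Y$ for $|Y|\le X^{o(1)}Z$. Implied constants, and the small positive constant $c$, may depend on all fixed parameters and may change from line to line. We write $n\sim N$ for $N<n\le2N$, $\E$ for a uniform average, and $e(x)=e^{2\pi ix}$. We fix a Schwartz function $\Phi\ge1_{[-1,1]}$ whose Fourier transform is supported in $(-1,1)$.

\section{Reduction to a coloring problem}

We first recall the mean value theorem, van der Corput's bound and the Hal\'asz--Montgomery inequality; see \cite[Chapters 8 and 9]{ik}.

\begin{lemma}\label{standard}
Let $X^\eps\le N\le X$ and $D(t)=\sum_{n\asymp N}a_nn^{-1-it}$ with $|a_n|\le1$. Fix an integer $R$ with $N^R\ge X$. For some $c=c(\eps)>0$ the following hold.
\begin{enumerate}
\item[(i)] $\int_{-T}^T|D|^2\ll1+T/N$ and $\int_{-2X}^{2X}|D|^{2R}\lap1$. In particular the set of $|t|\le X$ with $|D(t)|>X^{-\delta}$ has measure $\lap X^{2R\delta}$.
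\item[(ii)] For $0\le\vartheta\le1$ and $|t|\le X^2$, the sum of $(n+\vartheta)^{it}$ over any interval of integers $n\asymp N$ is $\ll N/(1+|t|)+NX^{-c}$.
\item[(iii)] If $\mathcal L\subset[-X,X]$ has measure at most $X^c$, then $\int_{\mathcal L}|D|^2\ll\log X$.
\end{enumerate}
\end{lemma}

Given an integer $J$, let $\mathcal J$ be the set of integers in $(3J,6J]$, let $\mathcal J^*$ be the set of primes in $\mathcal J$, and put
$$w(n)=\E_{j\in\mathcal J^*}\,j1_{j\mid n}.$$
The next lemma will allow us to insert this weight into sums.

\begin{lemma}\label{matrix}
For $j\in\mathcal J^*$ and $\nu\in\Z$, let $Z_j(\nu)$ be an $n\times n$ Hermitian matrix of norm $O(1)$. Suppose that $Z_j$ has period $j$ and mean zero. If $R$ is a fixed positive integer and $(6J)^{2R}\le S$, then
$$\E_{0\le\nu\le S}\big\|\E_{j\in\mathcal J^*}Z_j(\nu)\big\|^{2R}\ll n|\mathcal J^*|^{-R}.$$
\end{lemma}

\begin{proof}
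Majorize the average by the weight $\Phi(\nu/S)/S$, majorize the norm by the trace of the $2R$-th power, and expand. Each term has period at most $S$, so by Poisson summation it may be replaced by its mean. By the Chinese remainder theorem the mean vanishes if some $j$ occurs exactly once. There remain $O(|\mathcal J^*|^R)$ terms, each of size $O(n)$.
\end{proof}

\subsection{The graph}
Let $M,P,L$ be positive integers depending on $X$, and put $H=P^2/L$ and $T=ML/P$. The \emph{cell} of a real number $x$ is $[x]=\lfloor Lx\rfloor$. The \emph{labels} are either all integers $a\sim P$ or all primes $a\sim P$. The bipartite graph $\G$ has the integers $1\le m\le M$ on one side and the cells $0\le y<T$ on the other. For each label $a$ coprime to $m$, there is an edge $(m,a)$ from $m$ to $[m/a]$.

Distinct fractions with denominators at most $2P$ differ by at least $1/4P^2$. So each cell lies on $O(H+1)$ edges, of which $O(H/j+1)$ have $j\mid m$. We call $\G$ \emph{admissible} if
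$$M=X^{\mu+o(1)},\qquad P=X^{\rho+o(1)},\qquad H=X^{h+o(1)}$$
for fixed exponents satisfying
\begin{equation}\label{adm}
0<h<\rho/2,\qquad \mu+h>5\rho,\qquad \mu+\rho\le1.
\end{equation}
Then $T=X^{\tau+o(1)}$ with $\tau=\mu+\rho-h$.

A \emph{$(v,\kappa)$-coloring} assigns colors to the vertices so that no color is given to more than $MX^{-v}$ integers, and at least $MPX^{-\kappa}$ edges are monochromatic. The \emph{defect} $v(\G)\in[0,1]$ is the supremum of those $v$ such that, for every $\kappa>0$, a $(v,\kappa)$-coloring exists for arbitrarily large $X$.

\begin{proposition}\label{first}
Suppose that the left side of \eqref{typeii} is $\gap1$ along a sequence on which $P=X^{\rho+o(1)}$, where $\eps\le\rho\le(1+\eps/4)/6$. Put $\eta=\eps/100$. Then there is an admissible graph of positive defect with exponents $\mu=1-\rho-\eta$, $\rho$ and $h=\eps/3-\eta$. If $\alpha$ is supported on primes, its labels may be taken to be the primes.
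\end{proposition}

\begin{proposition}\label{second}
Every admissible graph with prime labels has defect zero.
\end{proposition}

If \eqref{typeii} fails for every $c>0$, then its left side is $\gap1$ along some sequence. So these two propositions prove Theorem \ref{main} when $\alpha$ is supported on primes, in the slightly wider range $P^6\le X^{1+\eps/4}$. We call this the \emph{prime case}. General $\alpha$ is treated in Section \ref{general}.

\subsection{Complexity}
Kolmogorov complexity will replace many rounds of pigeonholing. We work relative to a finite string, the \emph{base}, which contains all the parameters and which we enlarge from time to time. Let $\dd(x\mid y)$ be the length of the shortest program that computes $x$ from $y$ and the base, divided by $\log_2X$. Informally, $x$ is one of $X^{\dd(x\mid y)}$ possibilities once $y$ is known. We write $\dd(x)$ when $y$ is empty.

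All our objects have $\dd=O(1)$. \emph{We omit $o(1)$ terms from relations involving $\dd$}; they are uniform in the base. We use only the following facts \cite[Chapters 1 and 2]{suv}.
\begin{itemize}
\item There are $\lap X^s$ objects $x$ with $\dd(x\mid y)\le s$. Hence any set of size $\gap X^s$ has an element with $\dd(x\mid y)\ge s$.
\item If $x$ lies in a set of size $\lap X^s$ that can be enumerated from $y$, then $\dd(x\mid y)\le s$. Sets defined by upper bounds on $\dd$ can be enumerated, and specifying the exact thresholds costs $o(1)$.
\item The chain rule $\dd(x,y)=\dd(x)+\dd(y\mid x)$ holds. It implies
\begin{equation}\label{common}
\dd(\cc)\le\dd(\cc\mid x)+\dd(\cc\mid y)+\dd(x)+\dd(y)-\dd(x,y).
\end{equation}
\end{itemize}

Consider a bipartite graph computable from the base. Suppose that its sides have sizes $\lap X^{s_1},X^{s_2}$ and degrees $\lap X^{d_1},X^{d_2}$, where $s_1+d_1=s_2+d_2$. Multiplying these bounds gives a bound $\lap X^s$ for the number of walks of a given length starting on a given side. Such a walk is \emph{$\theta$-generic} if it has $\dd\ge s-\theta$. Every edge and vertex of a $\theta$-generic walk is again $\theta$-generic.

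\begin{lemma}\label{walk}
Suppose that an edge is $\theta$-generic and that $\dd(\cc\mid x)\le\theta$ for both its endpoints $x$. For each fixed $t$, the edge extends to an $O_t(\theta)$-generic walk of length $t$, all of whose vertices satisfy $\dd(\cc\mid x)\le\theta$.
\end{lemma}

\begin{proof}
Let the walk constructed so far end with an edge $E$ at a vertex $x$ on side $i$. Then $\dd(E\mid x,\cc)\ge d_i-O(\theta)$. The edges at $x$ whose other endpoint $x'$ has $\dd(\cc\mid x')\le\theta$ can be enumerated from $(x,\cc)$, and $E$ is one of them. So there are $\gap X^{d_i-O(\theta)}$ of them. Append one of maximal complexity given the walk so far.
\end{proof}

\begin{lemma}\label{witness}
Let $\G$ be admissible and $v>v(\G)$. There is $\kappa>0$ such that the following holds for all large $X$ and every base. If an edge $(m,a)$ is $\kappa$-generic, $\dd(\cc\mid m)\le\kappa$ and $\dd(\cc\mid[m/a])\le\kappa$, then $\dd(\cc)\le v$.
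\end{lemma}

\begin{proof}
Suppose $\dd(\cc)>v$, so that $\dd(m\mid\cc)\le\mu-v+\kappa$. Let $f_1,f_2$ be the partial functions computed by shortest programs taking $m$ and $[m/a]$ to $\cc$. Give an integer $m'$ the color $f_1(m')$ if this is defined and $\dd(m'\mid f_1(m'))\le\mu-v+\kappa$. Give a cell $y$ the color $f_2(y)$ if this is defined. Give every other vertex a color of its own. The monochromatic edges can be enumerated from the two programs, and $(m,a)$ is among them. So there are $\gap MPX^{-3\kappa}$ of them, and we have a $(v-2\kappa,4\kappa)$-coloring. For small $\kappa$ and large $X$ this contradicts $v>v(\G)$.
\end{proof}

\section{First step: from a bilinear sum to a coloring}

In this section we prove Proposition \ref{first}. We may take $\delta$ to be small in terms of $\eps$. Put $T_*=X^{1-\eps}$ and $\mathcal L=\{|t|\le X:|A(t)|>X^{-\delta}\}$.

\subsection{A bounded test function}
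Write $B\overline A=\sum_gD_g$, where
$$D_g(t)=\sum_{(m,a)=g}\frac{\beta(m)\overline{\alpha(a)}}{ma}\Big(\frac ma\Big)^{-it}.$$
This sum has $O(X/g^2)$ terms. By the spacing of fractions, $O(X^\eps/g^2+1)$ of the frequencies $\log(m/a)$ lie in any interval of length $1/T_*$. Hence the norm of $D_g$ in $L^2[-T_*,T_*]$ is $\ll g^{-2}+g^{-1}X^{-\eps/2}$. It follows that $D=\sum_{g\le X^{\eps/4}}D_g$ differs from $B\overline A$ by $O(X^{-\eps/4})$, both pointwise and in this norm. Define
$$G(y)=W(yP^2/X)\int_{\mathbb R\setminus\mathcal L}D(t)\Phi(t/T_*)y^{it}\,dt,$$
where $W$ is a fixed bump function on $(0,\infty)$ such that the first factor is $1$ at all the fractions $m/a$ above.

The integral over all of $\mathbb R$ is $O(1)$ by the same spacing bound. The integral over $\mathcal L$ is $\lap1$ by Lemma \ref{standard}(i), (iii) and Cauchy--Schwarz. Treating the derivative likewise, and writing $\widetilde G(t)=\int G(y)y^{-it}\,dy/y$, we find
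\begin{equation}\label{Gprops}
G(y)\lap1,\qquad yG'(y)\lap X^{1-\eps},\qquad \widetilde G(t)\ll X^{-\delta}.
\end{equation}
By hypothesis,
$$\sum_{g\le X^{\eps/4}}\sum_{(m,a)=g}\frac{\overline{\beta(m)}\alpha(a)}{ma}G(m/a)=\int_{\mathbb R\setminus\mathcal L}|D(t)|^2\Phi(t/T_*)\,dt\gap1.$$
The inner sum is $\lap g^{-2}$, so it is $\gap1$ in absolute value for some $g\lap1$. If $\alpha$ is supported on primes then $g=1$. Replace $\alpha(a)$ by $\alpha(ga)$ and $P$ by $\lfloor P/g\rfloor$, discarding at most one label.

Choose $M=X^{1-\rho+o(1)}$ so large that $G(m/a)=0$ for $m>M/2$, and choose $L$ with $H=X^{\eps/3+o(1)}$. By \eqref{Gprops}, $G$ is constant on cells up to an error $O(X^{-c})$. For a weight $w'$ put
$$Q(w')=\frac1M\sum_{m\in\Z}w'(m)\Big|\frac1P\sum_{(a,m)=1}\alpha(a)G([m/a]/L)\Big|^2 .$$
By Cauchy--Schwarz, $Q(1)\gap1$.

\subsection{Passing to multiples of small primes}
Take $J=\lfloor X^\eta\rfloor$. We claim that
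\begin{equation}\label{transfer}
Q(w)=Q(1)+O(X^{-c}).
\end{equation}
Expand $Q(w-1)$ as a sum over triples $(m,a,b)$ with $(m,ab)=1$, and sort them by $\sigma=\lfloor LPm/ab\rfloor$. Let $V_\sigma$ be the set of the $O(P)$ pairs $(b,y)$ with $b\sim P$ and $|y-\sigma b/P|\le3$. Each triple joins the elements $(b,[m/a])$ and $(a,[m/b])$ of $V_\sigma$. Let $Z_{j,\sigma}$ be the symmetric matrix on $V_\sigma$ obtained by giving weight $j1_{j\mid m}-1$ to each triple with $j\nmid ab$. Put $f_\sigma(b,y)=\overline{\alpha(b)}G(y/L)$. Only $O(1)$ primes $j\in\mathcal J^*$ divide $ab$, so
$$Q(w-1)=\frac1{MP^2}\sum_{0\le\sigma\le T}\big\langle \E_{j\in\mathcal J^*}Z_{j,\sigma}f_\sigma,f_\sigma\big\rangle+O(X^{-c}).$$

The absolute row sums of $Z_{j,\sigma}$ are $O(H)$. The translation $m\mapsto m+\nu ab$ sends $\sigma$ to $\sigma+\nu LP$ and $(b,y)$ to $(b,y+\nu Lb)$. Under this identification, $Z_{j,\sigma+\nu LP}$ has period $j$ in $\nu$ and mean zero. Here $\nu$ runs up to $S=M/P^2\ge P^{5/2}$. Choose an integer $R$ with $\rho<R\eta<5\rho/4$. By Lemma \ref{matrix}, the norm of $\E_jZ_{j,\sigma}$ is $O(HX^{-c})$ on average over $\sigma$. Since $\|f_\sigma\|^2\lap P$ and $TH=MP$, this proves \eqref{transfer}.

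Now replace $(M,L)$ by $(\lceil M/J\rceil,LJ)$, and let $\G$ be the resulting graph. It has the stated exponents and is admissible. Let $\mathcal B$ be the operator
$$\mathcal BF(m)=\frac1P\sum_{(a,m)=1}\alpha(a)F([m/a]),$$
with the uniform probability measure on each side of $\G$. Put $G_j(y)=G(jy/L)$. Then \eqref{transfer} gives $\E_{j\in\mathcal J^*}\|\mathcal BG_j\|^2\gap1$. By the spectral theorem and Jensen's inequality, for every fixed $\ell$,
\begin{equation}\label{power}
\E_{j\in\mathcal J^*}\langle(\mathcal B^*\mathcal B)^\ell G_j,G_j\rangle\gap1.
\end{equation}

The $G_j$ are nearly orthogonal. Indeed, let $\Gamma(y,y')=\E_{j\in\mathcal J^*}G_j(y)\overline{G_j(y')}$. Comparing sums with integrals and using Plancherel's theorem,
$$\E_{y,y'}|\Gamma(y,y')|^2\ll\iint|\widetilde G(t)|^2|\widetilde G(t')|^2\big|\E_{j\in\mathcal J^*}j^{i(t-t')}\big|^2\,dt\,dt'+X^{-c}.$$
By \eqref{Gprops} we may restrict to $|t|,|t'|\le X$. H\"older's inequality and Lemma \ref{standard}(i) then bound the integral by $X^{-2\delta/R'+o(1)}$ for any integer $R'>1/\eta$. So $\E|\Gamma|^2\le X^{-4\delta_1}$ for some $\delta_1>0$ independent of $\ell$.

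\subsection{Extracting a color}
Expand \eqref{power} as a sum over walks $x_0,\dots,x_{2\ell}$ that start at a cell. We find $\gap T(PH)^\ell$ walks with $|\Gamma(x_0,x_{2\ell})|\ge X^{-\delta_1}$. At most $O(T^2X^{-2\delta_1})$ pairs of cells have this property. Put the set of these pairs in the base and choose a $0$-generic walk with endpoints in it.

Let $f(t)=\dd(x_0\mid x_t)$, so that $f(2\ell)\le\tau-2\delta_1$. By genericity, the edge $E$ leaving $x_t$ has the same complexity given $x_t$ as given $(x_0,x_t)$. Hence $\dd(x_0\mid E)=f(t)$, and so $f(t+1)\ge f(t)$. Choose $t$ with $f(t+1)\le f(t)+1/\ell$, and put $\Delta=\tau-f(t)\ge2\delta_1$. With $z=x_0$ and $E=(m,a)$, the chain rule gives
\begin{equation}\label{partner}
\dd(z\mid E)\le\tau-\Delta,\qquad \dd(m\mid z)\le\mu-\Delta+1/\ell,\qquad \dd([m/a]\mid z)\le\tau-\Delta+1/\ell.
\end{equation}

Call any cell $z$ and edge $E$ satisfying \eqref{partner} \emph{partners}. The set of partners can be enumerated and has an element of complexity $\mu+\rho+\tau-\Delta$, while each edge has $\lap X^{\tau-\Delta}$ partners. So $\gap MP$ edges have $\gap X^{\tau-\Delta}$ partners each. A random choice now gives a list of $\lap X^\Delta$ cells that contains a partner of each of $\gap MP$ edges.

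Add the list to the base. Choose a $0$-generic edge $(m,a)$ among these, and let $\cc$ be the position of one of its partners in the list. Then $\dd(\cc)\le\Delta$. The chain rule and \eqref{partner} give
$$\dd(\cc)\ge\Delta-1/\ell,\qquad \dd(\cc\mid m)\le1/\ell,\qquad \dd(\cc\mid[m/a])\le1/\ell.$$
As $\ell$ is arbitrary, Lemma \ref{witness} gives $v(\G)\ge2\delta_1$. This proves Proposition \ref{first}.

\section{Second step: ruling out colorings}

In this section all labels are prime. Proposition \ref{second} will follow from an increment.

\begin{lemma}\label{increment}
Let $\G^+$ be admissible with exponents $(\mu^+,\rho,h^+)$, where $h^+\ge\eps_0>0$. There are arbitrarily small $\eta>0$ and admissible graphs $\G$ with exponents $(\mu^+-\eta,\rho,h^+-\eta)$ such that
$$v(\G)\ge(1+c_0)(v(\G^+)-\eta),$$
where $c_0>0$ depends only on $\eps_0$.
\end{lemma}

Indeed, if the defect were positive, we could multiply it by $1+c_0/2$ any number of times, keeping $h$ above half its initial value. This is absurd, since defects are at most $1$.

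Let $\G^+$ have parameters $M^+,P,L^+,H^+,T^+$ and cells $[\,\cdot\,]^+$. Fix a large integer $\ell$, and then a sufficiently small $\iota>0$. With $C_1$ a large absolute integer, put
$$I=\lfloor X^\iota\rfloor,\qquad V=I^{C_1},\qquad J=\big\lfloor(M^+/P^3I)^{1/\ell}\big\rfloor=X^{\eta+o(1)}.$$
Then $\rho/\ell\le\eta\le1/\ell$. Let $\G$ have parameters $M=\lceil M^+/J\rceil$, $P$ and $L=L^+J$, so that $H=H^+/J$ and $T\asymp T^+$. For large $\ell$ this graph is admissible and $\eta\le h^+/4$.

We need three lemmas. The first replaces a coloring by a set cut out by one condition on cells and one periodic condition.

\begin{lemma}[A product set]\label{product}
Let $0\le v<v(\G^+)$ and $\theta,\kappa>0$. For arbitrarily large $X$ there are a base, a coloring $\chi$ contained in the base, and a function
$$\Omega(n,a,b)=\Theta_a([n/b]^+)\,\omega_{a,b}(n)$$
of an integer $n$ and labels $a,b$, with the following properties.
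\begin{enumerate}
\item[(i)] Both factors take values in $\{0,1\}$. The function $\Theta_a$ is supported on $[0,T^+)$. The function $\omega_{a,b}$ has period $ab$ and vanishes unless $(n,ab)=1$.
\item[(ii)] $\E_{m\le M}\E_{j\in\mathcal J}\E_{a,b}\,\Omega(jm,a,b)\ge X^{-\kappa}$.
\item[(iii)] If $\Omega(n,a,b)=1$ and $\cc=\chi([n/b]^+)$, then
$$\dd(\cc\mid[n/a]^+,b)\le\theta,\qquad \dd(n\mid\cc,b)\le\mu^+-v+\theta.$$
\end{enumerate}
\end{lemma}

The second says that averages of such functions are very regular. Split $[1,M]$ into $V^3$ intervals $\mathcal I$ of nearly equal length. Let $\mathfrak r_g$ be the Ramanujan sum. For $F\colon[1,M]\to[0,1]$ define
$$F^\sharp(m)=\sum_{g\le I}\frac{\mathfrak r_g(m)}{\phi(g)}\,\E_{m'\in\mathcal I}F(m')\mathfrak r_g(m')\qquad(m\in\mathcal I).$$
Since $|\mathfrak r_g(m)|\le(g,m)$, the divisor bound gives $F^\sharp\lap1$.

\begin{lemma}[Twisted averages]\label{twisted}
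There is $c_1>0$ such that the following holds for all but a proportion $X^{-c_1}$ of the pairs of labels $a,a'$, with $q=aa'$. Let $\Theta$ and $\omega_b$ take values in $\{0,1\}$, where $\Theta$ is supported on $[0,T^+)$, and $\omega_b$ has period $qb$ and vanishes on multiples of $b$. Then
$$F(m)=\E_{j\in\mathcal J}\E_b\,\Theta([jm/b]^+)\,\omega_b(jm)$$
satisfies $\E_{m\le M}|F(m)-F^\sharp(m)|^2\le X^{-c_1}$.
\end{lemma}

The third concerns the rare configurations mentioned in the introduction. Define $k$ by $k\rho<\mu^+-h^+/2\le(k+1)\rho$. By \eqref{adm} we have $k\ge4$, and hence
\begin{equation}\label{k}
\mu-k\rho\ge h^+/4,\qquad 2(k-1)\rho\ge(k+2)\rho>\tau.
\end{equation}
A tuple $\mathbf s=(m,p,r,a_1,\dots,a_k)$ is \emph{special} if $1\le m\le M$, $1\le r\le H$, the numbers $p,a_1,\dots,a_k$ are distinct labels, and
$$a_1\cdots a_k\mid pm+r.$$
There are $X^{\mu+\rho+h+o(1)}$ special tuples. Each pair $(m,a_i)$ occurs in $O(H)$ of them, because $r$ then determines $p$ modulo $a_i$.

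\begin{lemma}[Special tuples]\label{special}
If $\mathbf s$ is special, $\dd(\mathbf s)\ge\mu+\rho+h-\theta$, and $\dd(\cc\mid[m/a_i])\le\theta$ for all $i$, then $\dd(\cc)\le C_0\theta$. Here $C_0$ depends only on $\eps_0$.
\end{lemma}

We first show how these three lemmas combine.

\begin{proof}[Proof of Lemma \ref{increment}]
We may assume $v(\G^+)>0$. Take $0\le v<v(\G^+)$ and $v'>v(\G)$. Let $\theta$ be small, let $\kappa$ be much smaller, and apply Lemma \ref{product}. The functions
$$F_{a,a'}(m)=\E_{j\in\mathcal J}\E_b\,\Omega(jm,a,b)\,\Omega(jm,a',b)$$
have the form required by Lemma \ref{twisted}. We claim that
\begin{equation}\label{amalg}
\E_{a_0}\E_{\mathbf s}\prod_{i=1}^kF_{a_0,a_i}(m)=\E_{a_0}\E_{m\le M}\big(\E_aF_{a_0,a}(m)\big)^k+O(X^{-c}),
\end{equation}
with $c$ independent of $\theta$ and $\kappa$.

On either side, each triple $(a_0,a_i,m)$ has density $\lap1$ with respect to the uniform measure. So we may replace every $F$ by $F^\sharp$. For fixed $p,r,a_1,\dots,a_k$, the variable $m$ on the left runs over a progression with difference $a_1\cdots a_k$ and $\gap X^{h^+/4}$ terms. On each interval $\mathcal I$, the product of the $F^\sharp$ is a sum of $I^k$ functions of size $\lap I^k$, whose periods are at most $I^k$ and coprime to $a_1\cdots a_k$. As $\iota$ is small, the progression may be replaced by all of $[1,M]$. This proves \eqref{amalg}.

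By Jensen's inequality and Lemma \ref{product}(ii), the main term in \eqref{amalg} is at least $X^{-2k\kappa}$. Hence a proportion $\gg X^{-2k\kappa}$ of the tuples $(\mathbf s,a_0,j_1,b_1,\dots,j_k,b_k)$ satisfy
$$\Omega(j_im,a_0,b_i)=\Omega(j_im,a_i,b_i)=1\qquad(1\le i\le k).$$
Choose one of maximal complexity, and add the $j_i,b_i$ to the base. Then $\dd(\mathbf s,a_0)\ge\mu+2\rho+h-\theta$. In particular $(m,a_0)$ is a $\theta$-generic edge of $\G$.

Put $\cc_i=\chi([j_im/b_i]^+)$ and $\cc=(\cc_1,\dots,\cc_k)$; these can be computed from $m$. The cell $[m/a]$ determines $[j_im/a]^+$ up to $O(1)$ choices. So Lemma \ref{product}(iii) gives
$$\dd(\cc_i\mid[m/a_0])\le\theta,\qquad \dd(\cc_i\mid[m/a_i])\le\theta,\qquad \dd(\cc_i)\ge\dd(m)-\dd(m\mid\cc_i)\ge v-\eta-2\theta.$$
For small $\theta$, Lemma \ref{witness} applied to the edge $(m,a_0)$ gives $\dd(\cc)\le v'$. Thus for every $i$,
$$\dd(\cc\mid[m/a_i])\le\dd(\cc\mid\cc_i)+\theta\le v'-v+\eta+3\theta.$$
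Lemma \ref{special} now yields $v-\eta-2\theta\le C_0(v'-v+\eta+3\theta)$. Letting $\theta\to0$, $v\to v(\G^+)$ and $v'\to v(\G)$ proves the lemma with $c_0=1/C_0$.
\end{proof}

\subsection{Proof of Lemma \ref{product}}
We work in $\G^+$ and drop the superscript. Fix an integer $N>2/\theta$, let $\kappa_1>0$ be sufficiently small, and put $\kappa_2=2N\kappa_1$. Take a $(v,\kappa_1)$-coloring $\chi$ and put it in the base. Give the cells outside $[0,T)$ a dummy color.

We first check that $v\le\mu-\rho$. By Cauchy--Schwarz there are $\gg MPHX^{-2\kappa_1}$ pairs of monochromatic edges $(n,b),(n',b')$ with a common cell. They satisfy $|nb'-n'b|\le4H$. If $n>16HP$, then $(n,n')$ determines $b/b'$, and so determines both labels unless the two edges coincide. The number of pairs is therefore $\ll P^2H^2+MP+M^2X^{-v}$, which gives the claim.

Call $(n,a,b)$ monochromatic if both $(n,a)$ and $(n,b)$ are monochromatic edges. There are at least $MP^2X^{-2\kappa_1}$ such triples. Put $S=M/P^2$. By H\"older's inequality there are $\gg P^4S^NX^{-\kappa_2}$ tuples $(n_0,a,b,\nu_1,\dots,\nu_N)$, with $0\le n_0<ab$ and $0\le\nu_t\le S$, such that $(n_t,a,b)$ is monochromatic for every $n_t=n_0+\nu_tab$. Choose one of maximal complexity. Let $\cc_t=\chi(n_t)$ and $\sigma_0=\lfloor LPn_0/ab\rfloor$.

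Since $[n_t/b]=\sigma_0a/P+\nu_tLa+O(1)$, we have $\dd(\cc_1,\dots,\cc_N\mid\sigma_0,\nu_1,\dots,\nu_N)\le\dd(a)\le1$. So there is $t$ with
\begin{equation}\label{stable}
\dd(\cc_t\mid\cc_1,\dots,\cc_{t-1},\sigma_0,\nu_1,\dots,\nu_N)\le1/N.
\end{equation}
Add the $\nu_s$ with $s\ne t$ to the base. Then $\dd(n_t,a,b)\ge\mu+2\rho-\kappa_2$.

For any cell $y$ and label $a$, put
$$\gamma(y,a)=\big(\chi((y\bmod La)+\nu_sLa)\big)_{s<t}.$$
Let $\omega_{a,b}(n)=1$ if $(n,ab)=1$ and $\gamma([n/b],a)=\gamma([n/a],b)$. Let $\Theta_a(y)=1$ if $0\le y<T$ and
\begin{equation}\label{Theta}
\dd\big(\chi(y)\mid\gamma(y,a),\lfloor Py/a\rfloor\big)\le1/N,\qquad \dd\big(y\mid\chi(y),y\bmod L\big)\le\mu-\rho-v+3\kappa_2.
\end{equation}
Otherwise let these functions vanish. Property (i) is clear.

For (iii), let $y=[n/b]$. The pair $([n/a],b)$ determines $\gamma(y,a)$, and $\lfloor Py/a\rfloor=P[n/a]/b+O(1)$. This gives the first bound. For the second, $b$ and $n\bmod b$ determine $y\bmod L$, while $y$ and $b$ determine $n$.

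We next show that our chosen triple has $\Omega(n_t,a,b)=1$. Write $n=n_t$ and $y=[n/b]$. Both values of $\gamma$ are $(\cc_1,\dots,\cc_{t-1})$, so $\omega_{a,b}(n)=1$. Also $\lfloor Py/a\rfloor=\sigma_0+\nu_tLP+O(1)$, so the first condition in \eqref{Theta} follows from \eqref{stable}.

For the second condition, note that each nonzero difference $n'-n$ is divisible by $O(1)$ labels. So there are $\lap PX^{-2\kappa_2}$ labels $b'$ for which more than $X^{\mu-\rho-v+2\kappa_2}$ integers $n'\ne n$ of color $\cc_t$ satisfy $n'\equiv n\pmod{b'}$. As $\dd(b\mid n)\ge\rho-\kappa_2$, the label $b$ is not one of them. Since $y\bmod L$ and $b$ determine $n\bmod b$, we get
$$\dd(y\mid\cc_t,y\bmod L,b)\le\mu-\rho-v+2\kappa_2.$$
Moreover $\dd(b\mid y\bmod L)\le h$ and $\dd(b\mid y)\ge h-\kappa_2$. Expanding $\dd(y,b\mid\cc_t,y\bmod L)$ in both orders gives the second condition.

The support of $\Omega$ can be enumerated, so $\sum_{n,a,b}\Omega(n,a,b)\gap MP^2X^{-\kappa_2}$. For fixed $a$,
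$$\sum_{n,b}(w(n)-1)\Omega(n,a,b)=\sum_y\Theta_a(y)\,\E_{j\in\mathcal J^*}Z_j(y),\qquad Z_j(y)=\sum_{[n/b]=y}\omega_{a,b}(n)(j1_{j\mid n}-1).$$
Here $Z_j\ll H$, and $Z_j(y+\nu La)$ has period $j$ in $\nu$ and mean zero. By the scalar case of Lemma \ref{matrix} with $R=1$, this sum is $\lap MPJ^{-1/2}$. For small $\kappa_1$ we may therefore insert the weight $w(n)$. Since $n\le2M$ on the support of $\Omega$, this gives (ii). \qed

\subsection{Proof of Lemma \ref{twisted}}
We keep the pairs $a\ne a'$ for which
\begin{equation}\label{charsum}
\E_{j\in\mathcal J}\,\psi(j)j^{it}e(\xi j)\ll1/V
\end{equation}
for all non-principal characters $\psi$ modulo $q$, all $|t|\le X^2$, and all rationals $\xi$ with denominator at most $I$. As $j<P$, only the primitive character inducing $\psi$ matters, and its conductor is $a$, $a'$ or $aa'$. Apply Gallagher's hybrid large sieve \cite[Chapter 9]{ik} to the $R$-th power of the sum, with $R=\lceil4\ell/\rho\rceil$. It shows that \eqref{charsum} fails for $\lap I^2V^{2R}$ primitive characters of conductor at most $4P^2$. For small $\iota$ this is below $P^{1/2}$, so we have discarded a proportion $O(P^{-1/3})$ of the pairs.

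By Lemma \ref{standard}(ii) and partial summation, \eqref{charsum} also holds for principal $\psi$, unless $\xi\in\Z$ and $|t|\le V$.

Let $\lambda$ be obtained from $F-F^\sharp$ by setting it to zero on the intervals $\mathcal I$ that meet $[1,M/I]$, and wherever $(m,q)>1$. The $\mathfrak r_g$ with $g\le I$ are almost orthogonal on each $\mathcal I$, and $1_{g\mid m}=g^{-1}\sum_{g'\mid g}\mathfrak r_{g'}(m)$. Hence
\begin{equation}\label{meanzero}
\E_{m\in\mathcal I}\,\lambda(m)1_{g\mid m}\lap1/P\qquad(g\le I),
\end{equation}
and $\E|F-F^\sharp|^2=\Sigma+O(X^{o(1)}/I)$, where $\Sigma=\E_{m\le M}\lambda(m)F(m)$. It suffices to show that $|\Sigma|^{4\ell+4}\lap1/I$.

\emph{Removing the periodic weights.} Define
$$\mathcal T\Theta(m,b)=\E_{j\in\mathcal J}\,\omega_b(jm)\Theta([jm/b]^+).$$
We let cells range over $\Z$, each with mass $1/T$. We let $m$ range over $\Z$, giving each pair $(m,b)$ mass $1/MP$. Regard $\lambda$ as a function of $(m,b)$. Then $\Sigma\lap\|\mathcal T^*\lambda\|$, and so
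$$|\Sigma|^{2\ell+2}\lap\langle(\mathcal T\mathcal T^*)^{\ell+1}\lambda,\lambda\rangle.$$
Put $\lambda^+(n)=\sum_{jm=n,\,j\in\mathcal J}\lambda(m)$. Up to a normalizing factor $\asymp T^{-1}(H^+)^{-2}(H^+J)^{-\ell}$, the inner product is a sum over chains
$$\Big[\frac nb\Big]^+=\Big[\frac{j_1m_1}{b_1}\Big]^+,\qquad \Big[\frac{j_t'm_t}{b_t}\Big]^+=\Big[\frac{j_{t+1}m_{t+1}}{b_{t+1}}\Big]^+\ (1\le t<\ell),\qquad \Big[\frac{j_\ell'm_\ell}{b_\ell}\Big]^+=\Big[\frac{n'}{b'}\Big]^+.$$
Each chain has weight $\lambda^+(n)\lambda^+(n')$ times a product of values of the functions $\omega_b$.

Let $u_t=j_1'\cdots j_t'j_{t+1}\cdots j_\ell$, $d=bu_0$ and $d'=b'u_\ell$. For $\nu\in\Z$, the substitution
$$n\mapsto n+\nu qd,\qquad m_t\mapsto m_t+\nu qb_tu_{t-1}/j_t,\qquad n'\mapsto n'+\nu qd'$$
permutes the chains and preserves all the periodic weights. We average over $1\le\nu\le I$ and then take absolute values.

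Put $D=PJ^\ell$ and $H'=H^+J^\ell$, so that $qID\asymp M^+$. Every chain has $d,d'\asymp D$ and $nd'-n'd\ll H'$. Given $(n,d,n',d')$, the divisor bound leaves $\lap1$ choices for $b,b'$ and all the $j_t,j_t'$. Each cell in the chain then has $O(1)$ choices, and each $(m_t,b_t)$ has $O(H)$ choices. Therefore
$$|\Sigma|^{2\ell+2}\lap\frac1{\mathcal N}\sum_{n,d,n',d'}W\Big(\frac dD\Big)W\Big(\frac{d'}D\Big)W_0\Big(\frac{nd'-n'd}{H'}\Big)\big|\E_{\nu\le I}\lambda^+(n+\nu qd)\lambda^+(n'+\nu qd')\big|.$$
Here $W,W_0$ are fixed nonnegative bump functions on $(0,\infty)$ and $\mathbb R$, the variables now run over all integers, and
$$\mathcal N=M^+DH'\asymp T(H')^2\asymp\frac{(M^+)^4}{I^2q^2T}.$$

By the divisor bound there are $\lap\mathcal N$ nonzero terms. Apply Cauchy--Schwarz and open the square to get
$$|\Sigma|^{4\ell+4}\lap\frac1I+\max_{1\le s\le I}\frac{|\mathcal Q_s|}{\mathcal N},$$
where
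$$\mathcal Q_s=\sum_{\substack{n_1\equiv n_2\ (qs)\\ n_3\equiv n_4\ (qs)}}\lambda^+(n_1)\cdots\lambda^+(n_4)\,W\Big(\frac{n_2-n_1}{qsD}\Big)W\Big(\frac{n_4-n_3}{qsD}\Big)W_0\Big(\frac{n_1n_4-n_2n_3}{qsH'}\Big).$$

\emph{Using the small factor.} From now on, exponents written as $I^{O(1)}$ are absolute. Insert smooth cutoffs to $M^+/I\ll n_i\ll M^+$. Regard the weight in $\mathcal Q_s$ as a function of $\log n_1$, $\log n_2$, $\log n_3$ and $T\log(n_1n_4/n_2n_3)$. It is supported in a box of side $O(I^2)$, and its derivatives of order $r$ are $O_r(I^r)$. Fourier inversion and Cauchy--Schwarz give, up to a negligible error,
\begin{equation}\label{Qs}
\frac{\mathcal Q_s}{\mathcal N}\ll I^{O(1)}\int_{|t|\le T'}\mathcal S(t)^2\,dt,\qquad \mathcal S(t)=\frac q{(M^+)^2}\sum_{r\bmod qs}\Big|\sum_{n\equiv r\ (qs)}\lambda^+(n)n^{it}\Big|^2,
\end{equation}
where $T'=I^3T$. Using multiplicative characters modulo $q$ and additive characters modulo $s$,
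$$\mathcal S(t)\ll\max_{f\bmod s}\ \sum_{\psi\bmod q}\big|\E_{j\in\mathcal J}\E_{m\le M}\lambda(m)\psi(jm)(jm)^{it}e(fjm/s)\big|^2.$$
Split $m$ into classes modulo $s$ and apply \eqref{charsum}. The only terms not covered have $\psi$ principal, $|t|\le V$ and $s\mid fm$. Their total is $\lap1/V$ by \eqref{meanzero}, because $m^{it}$ varies by $O(1/V)$ on each relevant interval $\mathcal I$. Hence
$$\mathcal S(t)\lap\frac I{V^2}\sum_{r\bmod s}\mathcal S_r(t)+\frac{1_{|t|\le V}}{V^2},\qquad \mathcal S_r(t)=\sum_{\psi\bmod q}\big|\E_{m\le M}\lambda(m)1_{m\equiv r\ (s)}\psi(m)m^{it}\big|^2 .$$

Now $\int_{|t|\le T'}\mathcal S_r^2$ is $\lap q^2T'/M^4$ times the number of quadruples in $[1,M]$ with
$$m_2=m_1+qd,\qquad m_4=m_3+qd',\qquad m_1d'-m_3d\ll M^2/qT'.$$
Separating the case $d=d'=0$ and using the divisor bound, this number is $\lap M^2+M^4/q^2T'$. By \eqref{adm} we have $q^2T\le M^2$, so the integral is $\lap I^3$. This is the step that limits Theorem \ref{main} to the exponent $1/6$. We conclude from \eqref{Qs} that $\mathcal Q_s/\mathcal N\lap I^{O(1)}V^{-3}$, which is at most $1/I$ if $C_1$ is large. \qed

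\subsection{Proof of Lemma \ref{special}}
In this proof, constants in $O(\theta)$ depend only on $\eps_0$. As $\dd(\cc)\le1+\theta$, we may assume that $\theta$ is small. Write $pm+r=ua_1\cdots a_k$, so that $u\ll M/P^{k-1}$. Then
$$\frac m{a_i}=\frac up\prod_{l\ne i}a_l+O(1/L).$$
So $u,p$ and the $a_l$ with $l\ne i$ determine $[m/a_i]$ up to $O(1)$ choices.

Fix $i<k$, and temporarily add $u,p$ and the $a_l$ with $l\ne i,k$ to the base. Let $u_0=u\prod_{l\ne i,k}a_l$. Form the bipartite graph on two copies of the labels in which $a,b$ are joined if $u_0ab\equiv r'\pmod p$ for some $1\le r'\le H$. Its degrees are at most $H$. The edge $(a_i,a_k)$ is $\theta$-generic, and $\dd(\cc\mid a_i),\dd(\cc\mid a_k)\le\theta$.

Take $t=\lceil\rho/h\rceil$. Lemma \ref{walk} extends this edge to an $O(\theta)$-generic walk of length $2t$, from $a_i$ to some $a'$. Its residues $r_1,r_1',\dots,r_t,r_t'$ satisfy
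$$a'r_1\cdots r_t\equiv a_ir_1'\cdots r_t'\pmod p.$$
Given $a_i,a'$ and $r_1,\dots,r_t$, the divisor bound leaves $\lap H^t/P$ choices for $r_1',\dots,r_t'$. Thus $\dd(a_i,a')\ge2\rho-O(\theta)$, and \eqref{common} gives $\dd(\cc)=O(\theta)$. In terms of the original base, we have shown that
$$\dd\big(\cc\mid u,p,(a_l)_{l\ne i,k}\big)=O(\theta)\qquad(i<k).$$

The tuple $\mathbf s$ is determined by $u,p,a_1,\dots,a_{k-1},r$. So each $a_i$ with $i<k$ has complexity $\rho-O(\theta)$ given $u,p$ and $(a_l)_{l\ne i,k}$. By the last display, this remains true if $\cc$ is also given. The chain rule now gives $\dd(a_1,\dots,a_{k-1}\mid u,p,\cc)\ge(k-1)\rho-O(\theta)$, and therefore
$$\dd(\cc\mid u,p)=O(\theta).$$

Finally, consider the graph that joins each pair $(u,p)$ to the cells $[un/p]$, where $n$ is a product of $k-1$ labels and $p\nmid un$. There are $\lap X^{s}$ pairs, with $s=\mu+\rho-(k-1)\rho$, and each has degree at most $P^{k-1}$. There are $O(T)$ cells, each of degree $\lap H$. Our tuple supplies a $\theta$-generic edge with $n=a_1\cdots a_{k-1}$. By Lemma \ref{walk} there is a second edge $(u',p',n')$ at the same cell such that
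$$\dd(\cc\mid u',p')=O(\theta),\qquad \dd(u,p,n,u',p',n')\ge\mu+\rho+h-O(\theta).$$

Suppose a label $a$ divides both $n$ and $n'$. Then $u(n/a)/p$ and $u'(n'/a)/p'$ differ by less than $1/LP<1/4P^2$, so they are equal. This leaves $\lap1$ choices for the second edge, which is impossible for small $\theta$. Hence $(n,n')=1$.

Genericity gives $u\gap X^{-\theta}M/P^{k-1}$. So $(u,p,u',p')$ confines the reduced fraction $n/n'$ to an interval of length $\lap X^{\theta-\tau}$. By \eqref{k}, this leaves $\lap X^{2(k-1)\rho-\tau+\theta}$ choices for $(n,n')$. It follows that $\dd(u,p,u',p')\ge2s-O(\theta)$, and \eqref{common} gives $\dd(\cc)=O(\theta)$. \qed

This completes the proof of Proposition \ref{second}, and so of the prime case.

\section{General coefficients}\label{general}

Suppose that Theorem \ref{main} fails. Proposition \ref{first} gives a graph with $\eps\le\rho\le1/6$, $\mu+\rho=1-\eps/100$ and $\tau=1-\eps/3$. It has $(v,\kappa)$-colorings for some fixed $v>0$ and arbitrarily small $\kappa$.

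Every label has a divisor $a_1$ that is either a prime exceeding $X^{\eps/4}$ or an integer in $(X^{\eps/8},X^{\eps/4}]$. By pigeonholing, $\gap MPX^{-\kappa}$ monochromatic edges have $m\sim M_1$ and $a_1\sim P_1$, with $a_1$ of a fixed one of these two kinds. In particular $M_1\gap MX^{-\kappa}$.

Let $A_1(t)=\sum a_1^{-1-it}$, summed over all $a_1\sim P_1$ of that kind. Let $A_2(t)=\sum a_2^{-1-it}$, summed over $P/2P_1<a_2\le2P/P_1$. Give the colors independent random signs, and let $B(t)=\sum_{m\sim M_1,\,m\le M}\pm m^{-1-it}$, where $m$ takes the sign of its color.

Put $T_1=TX^{-2\kappa}$, and integrate $|A_1A_2B|^2$ against $(1-|t|/T_1)_+$. After taking the expectation, all terms in the expansion are nonnegative. By Cauchy--Schwarz, $\gap MPHX^{-2\kappa}$ pairs of our edges share a cell, and each pair contributes $\gg T_1/(MP)^2$. Hence
\begin{equation}\label{lower}
\E\int_{|t|\le T}|A_1A_2B|^2\,dt\gap X^{-4\kappa}.
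\end{equation}

Choose $\delta'>0$ so small that the set of $|t|\le T$ with $|A_1(t)|>X^{-\delta'}$ has measure at most $X^{v/2}$. Since $\E|B(t)|^2\lap X^{\kappa-v}$, this set contributes $\lap X^{\kappa-v/2}$. The remaining $t$ contribute $O(X^{-c})$, with $c$ independent of $\kappa$. If $P_1\le X^{\eps/4}$, this follows from Lemma \ref{standard}(i) applied to $A_2B$. Otherwise it follows from the prime case applied to $A_1$ and $X^{-o(1)}A_2B$, with $M_1P$ in place of $X$ and $\eps/4$ in place of $\eps$. For small $\kappa$ this contradicts \eqref{lower}, and Theorem \ref{main} is proved.

To deduce Corollary \ref{mont}, we may assume $s=2k-c'$ with $c'$ small. Put $X=N^k$ and $A(t)=(2N)^{-1}\sum_{n\sim N}\overline{a_n}n^{-it}$. For small $\delta$, the set where $|A|>X^{-\delta}$ contributes $O(\log X)$ to $\int_0^T|A|^s$, by Lemma \ref{standard}. The set where $|A|\le1/X$ contributes $O(1)$. Elsewhere $|A|^s\le X^{c'}|A\cdot A^{k-1}|^2$. The coefficients of $A^{k-1}$ are $\lap1$, so Theorem \ref{main} bounds this last contribution by $O(1)$ when $c'$ is small.

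\section{Sieve analysis}\label{sieve}

It remains to prove Theorem \ref{primes}. We use Watt's theorem \cite{watt}: if $|a_n|\le1$ and $N\le T^{1/4}$, then
\begin{equation}\label{watt}
\int_{-T}^T|\zeta(\tfrac12+it)|^4\Big|\sum_{n\sim N}a_nn^{-1-it}\Big|^2\,dt\le \frac{T^{1+o(1)}}N.
\end{equation}
Fix a smooth, compactly supported $\varphi\ge0$ with integral $1$, and put
$$S_T(f;x)=\sum_n\frac{f(n)}n\,T\varphi\big(T\log(n/x)\big).$$
Let $T=X^{1-\eps}$, and let $T_0$ be a sufficiently large power of $\log X$.

\begin{lemma}\label{compare}
Let $z\asymp X^{1/u}$ with $u\ge6$. Let $\xi$ be a bounded nonnegative function supported on $\mathcal R(z)$. Suppose that $\xi$ is a sum of $\log^{O(1)}X$ convolutions $\xi_1*\xi_2$ of bounded functions, supported on ranges $[1,D_1]$ and $[1,D_2]$ with $D_2\ll X^{1/5}$ and $D_1^2D_2\ll X$. Put $f=\xi*1_{\mathcal R(z)}$. For each fixed $\delta>0$,
$$|S_T(f;x)-S_{T_0}(f;x)|\le\delta/\log X$$
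for all $x\in[X,2X]$ outside a set of measure $O(X/\log^CX)$.
\end{lemma}

\begin{proof}
Put $\eps_1=\eps/10$ and $z_0=X^{\eps_2}$, with $\eps_2$ small. Buchstab's identity reads
$$1_{\mathcal R(z)}(n)=1_{\mathcal R(z_0)}(n)-\sum_{\substack{z_0\le p<z\\ p\mid n}}1_{\mathcal R(p)}(n/p).$$
Bound the first term above and below by the sieve weights of level $X^{\eps_1/4}$ from the fundamental lemma \cite[Lemma 6.3]{ik}. In the second term, split $p$ into ranges $[P,P')$ with $P'/P=1+\log^{-3}X$, and replace $\mathcal R(p)$ by $\mathcal R(P)$ or $\mathcal R(P')$. This produces functions $f^-\le f\le f^+$. The second replacement matters only when $n$ has two prime factors in the same range. Since $\sum_d\xi(d)/d\ll1$ and $D_1D_2\ll X^{3/5}$, we get
$$S_{T_0}(f^+-f^-;x)\ll\frac{e^{-\eps_1/4\eps_2}}{\eps_2\log X}+\frac1{\log^2X}.$$
This is acceptable for small $\eps_2$, so it suffices to treat $f^\pm$.

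On $[X/2,4X]$, each of $f^\pm$ is a sum of $\log^{O(1)}X$ convolutions localized to dyadic ranges. Let $F(t)\ll\log^{O(1)}X$ be the Dirichlet polynomial of one of them. By Plancherel's theorem and Chebyshev's inequality, it is enough to show that
$$\int|F(t)|^2\,|\widehat\varphi(t/T)-\widehat\varphi(t/T_0)|^2\,dt\ll T_0^{-1/2}\log^{O(1)}X.$$
The ranges $|t|\le T_0^{1/2}$ and $|t|>T_2=X^{1-\eps_1}$ are acceptable trivially, so consider the remaining $t$.

For a term of the Buchstab sum we have $F=AB$, where $A$ is a sum over the primes in an interval. Theorem \ref{main} deals with the $t$ at which $|A(t)|$ is at most a small negative power of $X$. Elsewhere we use $A(t)\ll T_0^{-1/2}$, which follows from the Vinogradov--Korobov zero-free region, and apply Lemma \ref{standard}(iii) to $B$.

For a sieve term we have $F=ZA_1A_2$. Here $Z$ is a smoothly weighted sum of $n^{-1-it}$ over $n\asymp N$, and $A_1,A_2$ have lengths $N_1,N_2$ with
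$$NN_1N_2\asymp X,\qquad N_2\ll X^{1/5},\qquad N_1^2N_2\ll X^{1+\eps_1/2}.$$
Mellin inversion gives
$$Z(t)\ll|t|^{-1}+N^{-1/2}\int|\zeta(\tfrac12+it+iv)|(1+|v|)^{-10}\,dv.$$
The first term is acceptable. By Cauchy--Schwarz, \eqref{watt} and the mean value theorem for $A_1^2A_2$, the second contributes
$$\lap\Big(\frac{T_2}{N^2N_2}\Big)^{1/2}\Big(1+\frac{T_2}{N_1^2N_2}\Big)^{1/2}\ll X^{-\eps_1/4}.\qedhere$$
\end{proof}

The averages $S_{T_0}$ can be evaluated by the prime number theorem. The indicators of the intervals $(x,x+x^\eps]$ can be approximated from above and below, to any fixed accuracy, using finitely many choices of $\varphi$. So taking $\xi$ to be the indicator of $\{1\}$, and letting $\delta$ tend to zero slowly, gives the assertion of Theorem \ref{primes} about rough numbers.

For the primes, take $z=(3X)^{1/6}$ and take $\varphi$ supported on $(0,1)$. Consider the dyadic boxes that meet the region $z\le p_1\le p_2\le p_3$, $p_1p_2p_3^3\le3X$. Let $\mathcal P_3$ be the set of triples of primes $\ge z$ lying in one of these boxes. For $n\in\mathcal R(z)\cap[X,3X)$ define
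\begin{align*}
g_1(n)&=1-\#\{p\mid n:p\le2\sqrt X\}+\#\{p_1p_2\mid n:p_1<p_2,\ p_1p_2<\sqrt X\},\\
g_2(n)&=\#\{(p_1,p_2,p_3)\in\mathcal P_3:p_1p_2p_3\mid n\},
\end{align*}
and let both vanish off $\mathcal R(z)$. Lemma \ref{compare} applies to each of the four terms. For $g_2$ we let $\xi_2$ carry $p_1$, noting that $p_1\ll X^{1/5}$ and $p_1p_2^2p_3^2\ll X$.

Only $O(X^{5/6})$ of these $n$ are not squarefree, and by Markov's inequality we may ignore them. The others have at most five prime factors. If there are two or three, then $g_1(n)\le0$ by inspection. If there are four, then all are at most $2\sqrt X$, and at most one of each two complementary pairs is counted, so again $g_1(n)\le0$. If there are five, then $g_1(n)\le6\le6g_2(n)$. Thus $g_1-6g_2$ is a minorant of the indicator of the primes.

The $n$ with a divisor in $[\sqrt X,3\sqrt X]$ contribute $o(1/\log X)$ to the long averages. For every other composite $n$ we have $g_1(n)\ge0$, except that $g_1(n)=-2$ when $n$ has exactly three prime factors, all below $\sqrt n$. Hence
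$$S_{T_0}(g_1-6g_2;x)\ge\frac{1-2I_1-6I_2-o(1)}{\log X},$$
where
$$I_1=\frac16\iint_{\substack{1/6\le x_i\le1/2\\ x_1+x_2+x_3=1}}\frac{dx_1\,dx_2}{x_1x_2x_3},\qquad I_2=\iiint_{\substack{1/6\le x_1\le x_2\le x_3\\ x_1+x_2+3x_3\le1}}\frac{6\,\omega(6(1-x_1-x_2-x_3))}{x_1x_2x_3}\,dx.$$

The first region is a hexagon of area $1/12$. The integrand is convex, and equals $36$ at the vertices and $27$ at the center. Dividing the hexagon into six triangles shows that its mean is at most $33$, so $2I_1\le11/12$. The second region is a simplex of volume $1/(6\cdot18\cdot24\cdot30)$. On it $x_1x_2x_3\ge1/216$, and the argument of $\omega$ lies in $[2,3]$, where $\omega(s)=(1+\log(s-1))/s\le3/5$. So $6I_2\le3/50$. Finally
$$1-\frac{11}{12}-\frac3{50}=\frac7{300}>\frac1{50},$$
and Theorem \ref{primes} follows.

\end{document}
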